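\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\Hd}{{\mathcal H}^{d}}
\newcommand{\pf}{\noindent{\sl Proof:~}}
\newcommand{\fin}{ \textsc{q.e.d.}\medskip}
\title{Affine Actions Which Are Proper Almost Everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $\G$ be a group of volume preserving affine transformations of a finite dimensional real vector space $V$, and write $L(\g)$ for the linear part of $\g$. Call a point $x$ {\it recurrent} if some bounded set contains $\g x$ for infinitely many $\g$. Call the action {\it almost proper} if the recurrent points form a Lebesgue null set.

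For countable $\G$, this is equivalent to the existence of a measurable fundamental domain. In one direction, select on each non-recurrent orbit a point of least norm. In the other, integrate over the domain the number of orbit points in a ball.

Our main result determines the almost proper groups of isometries of Minkowski space with Zariski dense linear part. No finite generation is assumed.

\begin{theorem}\label{main}
Let $\G$ be a subgroup of $SO_{0}(m,1)\ltimes\R^{m,1}$, $m\geq 2$, with Zariski dense linear part. If $m=2$, assume that $\G$ has no fixed point. Let $\delta\in[0,\infty]$ be the exponent of convergence of $\sum_{\g}\Vert L(\g)\Vert^{-s}$. Then the action is almost proper if and only if $\delta\leq 1$.
\end{theorem}

The same method applies to the affine actions given by infinitesimal deformations of discrete groups.

\begin{theorem}\label{adjoint}
Let $S$ be a connected noncompact simple Lie group with trivial center, other than $PU(m,1)$, $m\geq 2$. Let a discrete Zariski dense subgroup of $S$ act affinely on the Lie algebra $\mathfrak s$, with linear part the adjoint representation. If the action has no fixed point, it is almost proper.
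\end{theorem}

An affine action of a closed surface group with Fuchsian linear part is never proper. This is due to G.~Mess \cite{Mess} in dimension 3, where W.~Goldman and G.~Margulis \cite{GM} gave a second proof, and to F.~Labourie \cite{Lab} in general. J.~Danciger and T.~Zhang \cite{DZ} extended it to Hitchin linear parts. Up to null sets, the situation turns out to be nearly the opposite.

\begin{theorem}\label{surface}
Let the fundamental group of a closed oriented hyperbolic surface act affinely on $\R^{n}$, $n\geq 2$, with Hitchin linear part.
\begin{itemize}
\item[(i)] The action is almost proper, with exactly two exceptions: $n=2$, and the Fuchsian actions on $\R^{3}$ which have a fixed point.
\item[(ii)] A Fuchsian action on $\R^{3}$ without fixed point preserves a nonempty open set $\mathcal D$, the complement of two convex sets, in which the orbit of a Baire generic point is dense.
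\end{itemize}
\end{theorem}

Thus in $\mathcal D$ the generic orbit is dense, while almost every orbit is closed and discrete.

For $\delta<1$, theorem \ref{main} is just the Borel--Cantelli lemma. The critical case $\delta=1$ is the delicate one. For a closed surface group on $\R^{3}$, the Borel--Cantelli series $\sum\Vert L(\g)\Vert^{-1}$ diverges, and the answer depends on the translation part. We show that almost every recurrent point lies on a plane belonging to a certain set $E$ of planes. This set has $\s$-finite Hausdorff measure in the critical dimension and is purely unrectifiable. The Besicovitch--Federer projection theorem then shows that its planes cover a null set.

Several ingredients are borrowed. The use of projections to measure a union of lines goes back to A.~Besicovitch \cite{Bes}. Blowing up at a radial limit point is a classical tool in rigidity, see \cite{Bow} \cite{Tuk}, and see \cite{KO} for a measurable rigidity theorem in a similar spirit. For $\delta>1$ we combine a Cantor set construction as in \cite{BJ} with a use of rotations inspired by \cite{AMS}. The closest earlier works known to us concern open sets: the properness criterion of \cite{GLM}, and the domains of discontinuity of \cite{Mess} \cite{KL}. Linear actions on Minkowski space are dual to the dynamics of geodesic hyperplanes, for which see \cite{Mil}.

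Our results do not settle the Auslander conjecture, the main open problem on proper affine actions \cite{DDGS}. We also do not know whether theorem \ref{adjoint} holds for $PU(m,1)$.

\section{Planes and affine transformations}

In sections 2 to 6, $S=SO_{0}(m,1)$, $V$ is either $\R^{m,1}$ or $\mathfrak s$, and $G=S\ltimes V$. Unless otherwise stated, $\G$ is a subgroup of $G$ on which $L$ is injective, with discrete Zariski dense image. We denote by $t(g)$ the distance by which $L(g)$ moves a base point of ${\mathbb H}^{m}$. The {\it exponent} of a subset of $\G$ is the exponent of convergence of $\sum e^{-st(\g)}$ over this subset. That of $\G$ is $\delta$, and $\delta\leq m-1$.

If $\G$ has no fixed point, then it is Zariski dense in $G$. Indeed, $V$ is irreducible, so the Zariski closure of $\G$ either contains $V$ or meets it trivially. In the second case it is semisimple and fixes a point.

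\subsection{A decomposition of $G$}

Let $A=\{a_{t}\}$ be the group of translations along a geodesic through the base point. Let $M=SO(m-1)$ be the group of rotations about this geodesic. Let $N^{\pm}=\exp{\mathfrak n}^{\pm}$, where $a_{t}$ acts on ${\mathfrak n}^{\pm}$ by $e^{\pm t}$. We have
$$
V=V^{+}\oplus V^{0}\oplus V^{-},
$$
where $a_{t}$ acts by $e^{t}$, $1$, $e^{-t}$. Put $d=\dim V^{-}$. Thus $d=1$ for Minkowski space and $d=m-1$ for $\mathfrak s$. In both cases
\begin{equation}\label{onto}
\xi V^{0}=V^{-}\quad\hbox{for every nonzero }\xi\in{\mathfrak n}^{-}.
\end{equation}
For $\mathfrak s$, this says that $(\R\oplus{\mathfrak{so}}(m-1))\xi=\R^{m-1}$.

The groups $U^{\pm}=N^{\pm}\times V^{\pm}$ are vector groups. The group $Z=M\ltimes V^{0}$ commutes with $A$ and normalizes $U^{\pm}$. The set $\Omega=U^{-}ZAU^{+}$ is the preimage under $L$ of the Zariski open cell $N^{-}MAN^{+}$. Each $g\in\Omega$ is uniquely a product
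$$
g=u_{g}\,z_{g}\,a_{t_{g}}\,v_{g},\qquad u_{g}\in U^{-},\ z_{g}\in Z,\ v_{g}\in U^{+}.
$$

\subsection{The space of planes}

An element $b=(\xi,\tau)$ of $U^{-}={\mathfrak n}^{-}\oplus V^{-}$ defines an affine subspace of codimension $d$, which we call the {\it plane}
$$
P_{b}=b\,(V^{+}\oplus V^{0}).
$$
Its equation is $\lambda_{b}(x)=0$, where
\begin{equation}\label{equation}
\lambda_{b}(x)=(b^{-1}x)^{-}=x^{-}-\xi x^{0}+\tfrac12\xi^{2}x^{+}-\tau .
\end{equation}

We view $U^{-}$ as an open subset of $G/ZAU^{+}$. So $G$ acts on it by birational maps: $g\cdot b=u_{gb}$, defined when $gb\in\Omega$. The group $U^{-}$ acts by translations, $Z$ acts linearly, $a_{t}$ acts as the homothety $e^{-t}$, and $U^{+}$ fixes $0$. Hence
\begin{equation}\label{action}
g\cdot b=u_{g}+e^{-t_{g}}\,(z_{g}v_{g})\cdot b .
\end{equation}
If $g$, $h$ and $j=v_{g}u_{h}$ belong to $\Omega$, then so does $gh$, and
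\begin{equation}\label{product}
\begin{array}{ll}
u_{gh}=g\cdot u_{h},\qquad& z_{gh}=z_{g}z_{j}z_{h},\\[2pt]
t_{gh}=t_{g}+t_{j}+t_{h},\qquad& v_{gh}=(z_{h}a_{t_{h}})^{-1}v_{j}\,(z_{h}a_{t_{h}})\,v_{h}.
\end{array}
\end{equation}

The group $\G$ contains an element $g_{0}$ with loxodromic linear part. After conjugating $\G$, we assume that $g_{0}\in ZA$ and $t_{g_{0}}>0$. Then $g_{0}$ acts linearly on $U^{-}$, with eigenvalues of modulus less than 1.

\subsection{Radial planes}

Fix Euclidean norms on $V$ and $U^{\pm}$, invariant under $M$. For $R\geq 2$, let $\G_{R}$ be the set of those $\g\in\G\cap\Omega$ such that $t_{\g}\geq 0$ and such that $u_{\g}$, $v_{\g}$ and the translation part of $z_{\g}$ have norm at most $R$. On $\G_{R}$ the difference $t_{\g}-t(\g)$ is bounded. In particular, only finitely many elements of $\G_{R}$ have $t_{\g}$ below a given bound.

Let $B_{\g}$ be the open ball of $U^{-}$ with center $u_{\g}$ and radius $e^{-t_{\g}}$. Define the Borel sets
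$$
E_{R}=\{b\in U^{-}:\ \vert b-u_{\g}\vert\leq Re^{-t_{\g}}\hbox{ for infinitely many }\g\in\G_{R}\},
\qquad E=\bigcup_{R}E_{R}.
$$
We say that $P_{b}$ is {\it radial} if $b\in E$.

\begin{lemma}\label{bounded}
Let $\mathcal C$ be a compact subset of $\Omega$. For $g,g'\in{\mathcal C}$ and $t$ large, $h=ga_{t}g'$ belongs to $\Omega$, and $u_{h}$, $z_{h}$, $v_{h}$, $t_{h}-t$ are bounded in terms of $\mathcal C$.
\end{lemma}

\pf Write $h=u_{g}z_{g}a_{t_{g}+t}\,j$ with $j=(a_{-t}v_{g}a_{t})g'$. As $a_{-t}v_{g}a_{t}$ tends to 1, $j$ stays in a compact subset of $\Omega$ for $t$ large. Moving $u_{j}$ to the left of $a_{t}$ contracts it.\fin

\begin{lemma}\label{similar}
For each $R$, there are an open ball $O_{R}$ centered at $0$ and a constant $\kappa$ with the following properties.
\begin{itemize}
\item[(i)] Every $\g\in\G_{R}$ maps $O_{R}$ into $B_{\g}$, and multiplies distances in $O_{R}$ by factors between $\kappa^{-1}e^{-t_{\g}}$ and $\kappa e^{-t_{\g}}$.
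\item[(ii)] For each $R_{1}$ there is $R_{2}$ such that $\g\cdot(E_{R_{1}}\cap O_{R})\subset E_{R_{2}}$ for all $\g\in\G_{R}$.
\end{itemize}
Moreover, if $b\in E$, $\s\in\G$ and $\s b\in\Omega$, then $\s\cdot b\in E$.
\end{lemma}

\pf Take $O_{R}$ so small that $vb$ stays in a compact subset of $\Omega$ for $\vert v\vert\leq R$ and $b\in O_{R}$. The maps $z_{\g}v_{\g}$ belong to a compact family of local diffeomorphisms fixing $0$. So (i) follows from (\ref{action}) after shrinking $O_{R}$.

Let $b\in E_{R_{1}}\cap O_{R}$, and let $\eta\in\G_{R_{1}}$ satisfy $\vert b-u_{\eta}\vert\leq R_{1}e^{-t_{\eta}}$ with $t_{\eta}$ large. Then $u_{\eta}\in O_{R}$. By (\ref{product}), the components $u$, $z$, $v$ of $\g\eta$ and the number $t_{\g\eta}-t_{\g}-t_{\eta}$ are bounded in terms of $R$ and $R_{1}$. By (i),
$$
\vert\g\cdot b-u_{\g\eta}\vert\leq\kappa R_{1}e^{-t_{\g}-t_{\eta}}.
$$
This proves (ii). For the last statement, write $\s\eta=(\s u_{\eta})(z_{\eta}a_{t_{\eta}}v_{\eta})$. Since $\s u_{\eta}$ tends to $\s b\in\Omega$, the same argument applies.\fin

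\section{Recurrent points and radial planes}

\begin{proposition}\label{easy}
Every point of a radial plane is recurrent.
\end{proposition}

\pf Let $\g\in\G_{R}$ and $\vert b-u_{\g}\vert\leq Re^{-t_{\g}}$. The element
$$
\g^{-1}b\,a_{t_{\g}}=v_{\g}^{-1}z_{\g}^{-1}\,(a_{-t_{\g}}u_{\g}^{-1}b\,a_{t_{\g}})
$$
is bounded in terms of $R$. If $x\in P_{b}$, then $a_{-t}b^{-1}x$ is bounded for $t\geq0$. So $\g^{-1}x$ is bounded independently of $\g$.\fin

We prove an almost everywhere converse when $\delta\leq d$. This hypothesis is used only through the next lemma.

\subsection{A packing inequality}

\begin{lemma}\label{packing}
Assume $\delta\leq d$. For each $R$ there is a constant $C$ such that, for every family ${\mathcal F}\subset\G_{R}$ whose balls $B_{\g}$ are disjoint,
$$
\sum_{\g\in{\mathcal F}}e^{-dt_{\g}}\leq C.
$$
\end{lemma}

\pf We may assume that $\mathcal F$ is finite, with at least two elements. Let $g$ be a power of $g_{0}$ which maps the ball of radius $R+1$ into $O_{R}$. The elements $g\g$, $\g\in{\mathcal F}$, map $O_{R}$ injectively onto disjoint subsets of $O_{R}$. Hence they freely generate a semigroup.

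We have $t(g\g)\leq t_{\g}+c$, where $c$ depends only on $R$ and $g_{0}$. By the triangle inequality, for $s>d$,
$$
\sum_{k\geq1}\Big(\sum_{\g\in{\mathcal F}}e^{-s(t_{\g}+c)}\Big)^{k}\leq\sum_{\g\in\G}e^{-st(\g)}<\infty .
$$
So the inner sum is less than 1. Now let $s$ tend to $d$.\fin

\subsection{Almost every recurrent point is on a radial plane}

\begin{proposition}\label{cover}
Assume $\delta\leq d$. Then each $E_{R}$ has finite Hausdorff measure $\Hd$. Furthermore, almost every recurrent point is carried by some element of $\G$ to a point of a radial plane.
\end{proposition}

\pf Fix $R$ and an integer $j$. List the elements of $\G_{R}$ with $t_{\g}\geq j$ by increasing $t_{\g}$. Keep an element if its ball is disjoint from the balls of those already kept. We obtain a family ${\mathcal F}_{j}$ to which lemma \ref{packing} applies. For every $\g\in\G_{R}$ with $t_{\g}\geq j$, there is an element $\eta=\eta_{j}(\g)$ of ${\mathcal F}_{j}$ such that
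$$
t_{\eta}\leq t_{\g},\qquad \vert u_{\g}-u_{\eta}\vert\leq2e^{-t_{\eta}}.
$$
Thus, for every $j$, the set $E_{R}$ is covered by the closed balls of center $u_{\eta}$ and radius $(R+2)e^{-t_{\eta}}$, $\eta\in{\mathcal F}_{j}$. Lemma \ref{packing} gives $\Hd(E_{R})<\infty$.

Let $X_{R}$ be the set of points $x$ such that $\vert x\vert\leq R$, and $\vert\g^{-1}x\vert\leq R$ for infinitely many $\g\in\G_{R}$. We claim that every recurrent point $x$ is carried by $\G$ into some $X_{R}$. Let $\g_{k}$ be distinct elements with $\g_{k}^{-1}x$ bounded. Then $\g_{k}$ is the product of $L(\g_{k})$ by a bounded translation on each side. Using the Cartan decomposition of $S$ and passing to a subsequence, we write
$$
\g_{k}=g_{k}a_{s_{k}}g'_{k},\qquad g_{k}\to g,\quad g'_{k}\to g',\quad s_{k}\to+\infty.
$$
As $L(\G)$ is Zariski dense, there are $\s,\s'\in\G$ with $\s g$ and $g'\s'$ in $\Omega$. By lemma \ref{bounded}, the elements $\s\g_{k}\s'$ eventually lie in a fixed $\G_{R}$. So $\s x\in X_{R}$ for a large integer $R$, as claimed.

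It remains to show that almost every $x\in X_{R}$ lies on a radial plane. The constants below depend on $R$. If $\g\in\G_{R}$ and $\vert\g^{-1}x\vert\leq R$, then
\begin{equation}\label{near}
\vert\lambda_{u_{\g}}(x)\vert=\vert(z_{\g}a_{t_{\g}}v_{\g}\g^{-1}x)^{-}\vert\leq C_{1}e^{-t_{\g}}.
\end{equation}
If also $t_{\g}\geq j$ and $\eta=\eta_{j}(\g)$, it follows from (\ref{equation}) that $x$ belongs to the slab
$$
\Pi_{\eta}=\{x:\ \vert x\vert\leq R,\ \vert\lambda_{u_{\eta}}(x)\vert\leq C_{2}e^{-t_{\eta}}\}.
$$
The volume of $\Pi_{\eta}$ is at most $C_{3}e^{-dt_{\eta}}$. By lemma \ref{packing} and the Borel--Cantelli lemma, almost every $x$ lies, for each $j$, in only finitely many slabs $\Pi_{\eta}$ with $\eta\in{\mathcal F}_{j}$.

Take such a point $x$ in $X_{R}$. Choose distinct $\g_{k}\in\G_{R}$ with $\vert\g_{k}^{-1}x\vert\leq R$ such that $u_{\g_{k}}$ converges to some $b$. By (\ref{near}), $x\in P_{b}$. For each $j$, the sequence $\eta_{j}(\g_{k})$ takes some value $\eta$ infinitely often. For this $\eta$ we have $t_{\eta}\geq j$ and $\vert b-u_{\eta}\vert\leq2e^{-t_{\eta}}$. Hence $b\in E_{R}$.\fin

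\section{The set of radial planes is unrectifiable}

Recall that a set of finite $\Hd$ measure is {\it purely unrectifiable} if it meets every $d$-dimensional $C^{1}$ submanifold in an $\Hd$-null set.

\begin{proposition}\label{unrectifiable}
Assume $\delta\leq d$. Assume also that $\G$ has no fixed point, or that $d<m-1$. Then each $E_{R}$ is purely unrectifiable.
\end{proposition}

\pf Suppose that $\Hd(E_{R}\cap Y)>0$ for some $d$-dimensional $C^{1}$ submanifold $Y$. Let $\Lambda\subset U^{-}$ be the support of the restriction of $\Hd$ to $E$. It is not empty. We estimate in two ways the dimension of the Zariski closure $W$ of $\Lambda\cap O_{R}$.

By lemma \ref{similar}, if $b\in\Lambda$ and $\s\in\G$, then $\s\cdot b\in\Lambda$ whenever it is defined. Let $g$ be a power of $g_{0}$ mapping $O_{R}$ into itself. Then $gW\subset W$, and so $gW=W$ by the descending chain condition. Since the iterates of $g$ bring every point into $O_{R}$, $W$ contains $\Lambda$. If $\G$ has no fixed point, it is Zariski dense in $G$, and therefore $W=U^{-}$. In any case, the projection of $\Lambda$ to ${\mathfrak n}^{-}$ is Zariski dense. Under either hypothesis we get
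$$
\dim W>d.
$$

A measurable set of finite $\Hd$ measure has density zero at $\Hd$-almost every point of its complement \cite[Theorem 6.2]{Mat}. By proposition \ref{cover}, we can thus choose $b\in E_{R}\cap Y$ such that, for every integer $R_{2}$,
\begin{equation}\label{density}
\Hd\big((E_{R_{2}}\setminus Y)\cap B(b,r)\big)=o(r^{d})\qquad(r\to0).
\end{equation}
Choose $\g_{k}\in\G_{R}$ with $t_{k}=t_{\g_{k}}\to\infty$ and $\vert b-u_{\g_{k}}\vert\leq Re^{-t_{k}}$. By (\ref{action}), the maps
$$
\phi_{k}(b')=e^{t_{k}}(\g_{k}\cdot b'-b)
$$
are given by a bounded sequence in $G$. We may assume that they converge on $O_{R}$ to a map $\phi$, given by an element of $G$.

Fix $R_{1}$, and take an integer $R_{2}$ as in lemma \ref{similar}. Let $F_{k}$ be the set of $b'\in E_{R_{1}}\cap O_{R}$ such that $\g_{k}\cdot b'\notin Y$. Then
$$
\g_{k}\cdot F_{k}\subset(E_{R_{2}}\setminus Y)\cap B\big(b,(R+1)e^{-t_{k}}\big).
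$$
By lemma \ref{similar} (i) and (\ref{density}), $\Hd(F_{k})$ tends to 0. So, for $\Hd$-almost every $b'\in E_{R_{1}}\cap O_{R}$, the point $\g_{k}\cdot b'$ lies in $Y$ for infinitely many $k$. For such a point, $\phi(b')$ belongs to the tangent space $T_{b}Y$.

As $R_{1}$ is arbitrary, $\Lambda\cap O_{R}$ is contained in $\phi^{-1}(T_{b}Y)$, which is semialgebraic of dimension at most $d$. Thus $\dim W\leq d$, a contradiction.\fin

\section{Main theorem up to the critical exponent}

For $y\in V^{0}$, let $\pi_{y}:U^{-}\to V^{-}$ be the linear map $\pi_{y}(\xi,\tau)=\tau+\xi y$.

\begin{lemma}\label{projection}
Let $F\subset U^{-}$ be a purely unrectifiable Borel set with $\Hd(F)<\infty$. Then $\pi_{y}(F)$ is Lebesgue null for almost every $y$.
\end{lemma}

\pf When $d=1$, the maps $\pi_{y}$ are, up to scale, the orthogonal projections to all the lines outside a hyperplane. The lemma is then the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mat}. This case suffices for theorems \ref{main} and \ref{surface}.

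In general we use the extension of this theorem to transversal families, by R.~Hovila, E.~and M.~J\"arvenp\"a\"a and F.~Ledrappier \cite{HJJL}. For linear maps $\pi_{y}$ to $\R^{d}$, depending affinely on $y$ in a bounded open set, it gives the desired conclusion under the following hypothesis. There is $c>0$ such that, for every unit vector $b$ with $\vert\pi_{y}(b)\vert\leq c$, the derivative $D$ of $y\mapsto\pi_{y}(b)$ satisfies $\det(DD^{t})\geq c^{2}$.

Let us check it. If $b=(\xi,\tau)$ is a unit vector, $y$ is bounded and $\tau+\xi y$ is small, then $\xi$ is bounded away from $0$. The derivative is the map $y'\mapsto\xi y'$, which is onto by (\ref{onto}). The lower bound follows by compactness.\fin

\begin{proposition}\label{critical}
Under the hypotheses of proposition \ref{unrectifiable}, the action of $\G$ on $V$ is almost proper.
\end{proposition}

\pf By proposition \ref{cover}, it is enough to show that the union of the planes $P_{b}$, $b\in E_{R}$, is null. This union is analytic, hence measurable. Fix $x^{+}$, and let $F$ be the image of $E_{R}$ under the diffeomorphism
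$$
(\xi,\tau)\mapsto(\xi,\tau-\tfrac12\xi^{2}x^{+}).
$$
Since $E_{R}$ is bounded, $F$ has finite $\Hd$ measure. It is purely unrectifiable by proposition \ref{unrectifiable}. By (\ref{equation}), the point $(x^{+},x^{0},x^{-})$ is in our union exactly when $x^{-}\in\pi_{x^{0}}(F)$. We conclude by lemma \ref{projection} and Fubini's theorem.\fin

If $\G$ is as in theorem \ref{main} and $\delta$ is finite, then $L$ is injective with discrete image. So proposition \ref{critical}, with $d=1$, proves the sufficiency of the condition $\delta\leq1$.

\section{Main theorem above the critical exponent}

We now prove that this condition is necessary. Here $V=\R^{m,1}$.

We first dispose of two degenerate cases. If $L$ is not injective, the translations of $\G$ span $V$, by irreducibility. Each of the infinitely many cosets of the translation subgroup then brings a given point into a fixed ball. If $L$ is injective and $L(\G)$ is not discrete, then $L(\G)$ is dense in $S$. By a theorem of L.~Auslander \cite[Theorem 8.24]{Rag}, the identity component of the closure of the linear part of a discrete subgroup of $G$ is solvable. So $\G$ is not discrete. In both cases every point is recurrent.

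We return to our standing assumptions, with $\delta>1$. This forces $m\geq3$.

\begin{proposition}\label{large}
If $\delta>1$, then $E$ contains a compact set of Hausdorff dimension greater than 1.
\end{proposition}

This is enough. A compact set of dimension greater than 1 projects to a set of positive length on almost every line \cite[Chapter 9]{Mat}. As in the proof of proposition \ref{critical}, it follows that the radial planes cover a set of positive measure. Its points are recurrent by proposition \ref{easy}.

For $g\in\Omega$, we write $r_{g}\in M$ and $y_{g}\in V^{0}$ for the linear and translation parts of $z_{g}$. We shall build a tree of elements along which $y_{\g}$ stays bounded.

\subsection{Rotations}

\begin{lemma}\label{rotations}
The elements $r_{\s}$, $\s\in\G\cap\Omega$, are dense in $M$.
\end{lemma}

\pf Let $M_{1}$ be their closure. Let $k$ tend to infinity along a sequence for which $r_{g_{0}}^{k}$ tends to 1. By (\ref{product}), $r_{\s g_{0}^{k}\s'}$ tends to $r_{\s}r_{\s'}$. So $M_{1}$ is a closed subsemigroup of $M$, hence a compact subgroup, hence algebraic. The $MA$ component of $L(g)$ is a rational function of $L(g)$. By Zariski density, $M_{1}A$ has the dimension of $MA$. As $M$ is connected, $M_{1}=M$.\fin

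For $\e>0$, let $\G(\e)$ be the set of $\g\in\G\cap\Omega$ such that $t_{\g}\geq10$ and the $N^{\pm}$ components of $L(\g)$ have norm at most $\e$. We fix $\e$ small, and let $D$ be the closed ball of radius $2\e$ in ${\mathfrak n}^{-}$. The following facts are direct consequences of (\ref{action}) and (\ref{product}).
\begin{itemize}
\item[-] For $\g\in\G(2\e)$, $L(\g)$ multiplies distances in $D$ by $e^{-t_{\g}}$, up to a factor 2. If $\g\in\G(\e)$, it maps $D$ into $D$.
\item[-] Any product of elements of $\G(\e)$ lies in $\G(2\e)$. One argues by induction, splitting off the first factor for $N^{-}$ and the last one for $N^{+}$.
\item[-] For $\g,\g'\in\G(2\e)$, the {\it junction} $j=v_{\g}u_{\g'}$ lies in $\Omega$, and $r_{j}$ is close to 1.
\end{itemize}
For $\s\in\G\cap\Omega$ and $k$ large, $g_{0}^{k}\s g_{0}^{k}$ belongs to $\G(\e)$, and we may arrange that $r_{g_{0}}^{k}$ is close to 1. By lemma \ref{rotations}, we can therefore fix a finite set $\Phi\subset\G(\e)$ such that the rotations $r_{\s}$, $\s\in\Phi$, are $\e$-dense in $M$.

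\subsection{A large finitely generated semigroup}

Call a family ${\mathcal W}\subset\G(2\e)$ {\it separated at level $\ell$} if $\ell\leq t_{w}\leq\ell+1$ for $w\in{\mathcal W}$, and the sets $L(w)D$ are at mutual distance at least $e^{-\ell}$. If two elements $w,w'$ of level $\ell$ violate the last condition, then $L(w^{-1}w')$ is bounded independently of $\ell$. By discreteness, we obtain:
\begin{itemize}
\item[$(*)$] A subset of $\G(2\e)$ of exponent greater than $s$ contains, at arbitrarily large levels $\ell$, separated families with at least $e^{s\ell}$ elements.
\end{itemize}

\begin{lemma}\label{semigroup}
There is a semigroup $\Delta$ of exponent greater than 1, generated by a finite subset of $\G(\e)$ containing $\Phi$. On $\Delta$, the components $u_{\g}$ and $v_{\g}$ are bounded, and the junctions stay in a compact subset of $\Omega$.
\end{lemma}

\pf Write $L(\g)=ca_{t}c'$ in the Cartan decomposition. Choose $\s,\s'\in\G$ such that $L(\s)c$ and $c'L(\s')$ lie in $\Omega$. By lemma \ref{bounded}, there is $k$ such that $g_{0}^{k}\s\g\s'g_{0}^{k}\in\G(\e)$ for $t$ large. The same $\s$, $\s'$, $k$ work on a neighborhood of $(c,c')$. By compactness finitely many choices suffice, so $\G(\e)$ has exponent $\delta$.

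Take $1<s<\delta$ and a family given by $(*)$ in $\G(\e)$. It generates a free semigroup. By the triangle inequality, the exponent of this semigroup is at least $s\ell/(\ell+2)$, which exceeds 1 for $\ell$ large. Adding $\Phi$ to the generators gives $\Delta$.

For fixed $\xi\in D$, a generator acts on the coordinate $\tau$ by an affine map, of slope at most $1/2$ in absolute value and with bounded constant term. Hence $u_{\g}=\g\cdot0$ is bounded on $\Delta$. The argument for $v_{\g}$ is symmetric. The junctions are then bounded, with linear part close to 1.\fin

\subsection{Proof of proposition \ref{large}}

Let $C_{0}>0$ bound $\vert y_{j}\vert$ for the junctions $j$ of $\Delta$, and $\vert y_{\s}\vert$ for $\s\in\Phi$.

Suppose first that $y_{\g}$ is unbounded on $\Delta$, and fix $w_{1}\in\Delta$ with $\vert y_{w_{1}}\vert\geq50C_{0}$. By (\ref{product}), for each $w\in\Delta$, either $w$ or $ww_{1}$ belongs to
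$$
\Delta'=\{w\in\Delta:\ \vert y_{w}\vert\geq20C_{0}\}.
$$
So $\Delta'$ has exponent greater than some $s>1$. Let ${\mathcal W}\subset\Delta'$ be given by $(*)$, at a large level $\ell$.

For $\g\in\Delta$, $\s\in\Phi$ and $w\in{\mathcal W}$, (\ref{product}) gives
$$
y_{\g\s w}=y_{\g}+r\,y_{w}+e,\qquad\vert e\vert\leq3C_{0},
$$
where $r\in M$ is close to $r_{\g}r_{\s}$. Since $m\geq3$, $M$ is transitive on the unit sphere of $V^{0}$. So, when $y_{\g}\neq0$, we can choose $\s$ such that the angle between $r\,y_{w}$ and $-y_{\g}$ is at most $\pi/3$. With this choice, or any choice if $y_{\g}=0$,
\begin{equation}\label{steer}
\vert y_{\g\s w}\vert^{2}\leq\vert y_{\g}\vert^{2}-\tfrac12\vert y_{\g}\vert\,\vert y_{w}\vert+4\vert y_{w}\vert^{2}.
\end{equation}
For each $\g$, a single element $\s_{\g}$ of $\Phi$ satisfies (\ref{steer}) for all $w$ in a subset ${\mathcal W}_{\g}$ of cardinality at least $e^{s\ell}/\#\Phi$.

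Consider the tree rooted at some element of $\Delta$, in which the children of $\g$ are the elements $\g\s_{\g}w$, $w\in{\mathcal W}_{\g}$. By (\ref{steer}), $\vert y\vert$ does not increase from parent to child once it exceeds $8\max_{\mathcal W}\vert y_{w}\vert$. Its increments are bounded, so it is bounded on the tree. If instead $y_{\g}$ is bounded on $\Delta$, we get such a tree by taking $\Delta'=\Delta$, ${\mathcal W}_{\g}={\mathcal W}$ and any $\s_{\g}$. In both cases, by lemma \ref{semigroup}, the tree lies in some $\G_{R}$.

By (\ref{action}), $\vert u_{\g'}-u_{\g}\vert\leq Ce^{-t_{\g}}$ for every descendant $\g'$ of $\g$. So $u_{\g}$ converges along each branch to a point of $E$, and these limits form a compact set $F$.

Along an edge, $t_{\g}$ increases by at most $\ell+c$, with $c$ independent of $\ell$. Since $\mathcal W$ is separated, two branches which split at generation $k$ give limits whose $\xi$ coordinates are at distance at least a constant times $e^{-k(\ell+c)}$. Divide mass equally among children. The mass distribution principle gives
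$$
\dim F\geq\frac{s\ell-\log\#\Phi}{\ell+c},
$$
which exceeds 1 for $\ell$ large. This completes the proofs of proposition \ref{large} and theorem \ref{main}.\fin

\section{Surface groups in dimension 3}

Let now $m=2$, and let $\Sigma=L(\G)\backslash{\mathbb H}^{2}$ be a closed surface, with unit tangent bundle $U\Sigma=L(\G)\backslash S$. Here $\delta=1$. So, by theorem \ref{main}, the action is almost proper if it has no fixed point. We prove the converse, and theorem \ref{surface} (ii).

\subsection{A circle of planes}\label{circle}

The following construction is standard, compare \cite{Mess} \cite{GLM}. Choose a smooth $\G$-equivariant map $q:{\mathbb H}^{2}\to V$, and view it as a function on $S$. Since $\Sigma$ is compact, $c^{-1}(q(cg)-q(c))$ is bounded for $c\in S$ and $g$ in a compact subset of $S$. Summing a geometric series, we see that the planes
$$
q(ca_{t})+c\,(V^{+}\oplus V^{0})
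$$
converge, as $t\to+\infty$, to a plane $P(c)$. It depends only on the class of $c$ in the circle $S/AN^{+}$, and does so continuously and equivariantly. The same series shows that, for $x\in P(c)$, the $V^{\pm}$ components of
\begin{equation}\label{relative}
(ca_{t})^{-1}\big(x-q(ca_{t})\big)
\end{equation}
are bounded for $t\geq0$.

Each $P(c)$ is a lightlike plane, so it has a future side and a past side. Let $\mathcal D$ be the set of points which are strictly in the future of one of these planes and strictly in the past of another. It is open and invariant, and its complement is the union of two convex sets. It contains the large multiples of any spacelike vector. By the intermediate value theorem on the circle, each point of $\mathcal D$ lies on at least two of the planes.

\subsection{An extension of the geodesic flow}

Let $w_{0}\in S$ conjugate $a_{t}$ to $a_{-t}$, and let $e_{0}$ be a unit vector of $V^{0}$. Set
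$$
{\mathcal X}=\{g\in G:\ g(0)\in P(c)\cap P(cw_{0}),\hbox{ where }c=L(g)\}.
$$
This set is invariant under $\G$ on the left and under $A$ on the right. The points $g(0)$, $g\in{\mathcal X}$, cover $\mathcal D$. The line $P(c)\cap P(cw_{0})$ has direction $ce_{0}$. So $c$ and the function
$$
y(g)=\langle g(0)-q(c),ce_{0}\rangle
$$
identify $\G\backslash{\mathcal X}$ with $U\Sigma\times\R$. In these coordinates $A$ acts by the geodesic flow on $U\Sigma$, and
$$
\frac{dy}{dt}=-f,\qquad f(c)=\frac{d}{dt}\Big\vert_{t=0}\langle q(ca_{t}),ce_{0}\rangle .
$$
The period of $f$ on the closed geodesic of $\g$ is the Margulis invariant $\mu(\g)$ of \cite{Mar1}. It satisfies $\mu(\g^{-1})=\mu(\g)$. Moreover, the mean of $f$ for the Liouville measure is zero \cite{Lab}.

\begin{lemma}\label{zero}
The following are equivalent: $\G$ has a fixed point; $\mu$ vanishes identically; the action is not almost proper.
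\end{lemma}

\pf If there is a fixed point, we may take $q$ constant, so $\mu=0$. If $\mu=0$, then $f$ is a coboundary by the theorem of Liv\v sic \cite{Liv}. All the $A$-orbits in $\G\backslash{\mathcal X}$ are then relatively compact. As $ga_{t}(0)=g(0)$, every point of $\mathcal D$ is recurrent. The last implication is theorem \ref{main}.\fin

\begin{proposition}
If $\G$ has no fixed point, the points whose orbit is dense in $\mathcal D$ form a dense $G_{\delta}$ subset of $\mathcal D$.
\end{proposition}

\pf We first show that $\mu$ takes both signs. A H\"older function on $U\Sigma$ with nonnegative periods is cohomologous to a nonnegative continuous function \cite{LT}. If this applied to $f$ or $-f$, the latter function would have mean zero, hence would vanish. This contradicts lemma \ref{zero}.

Next, suppose that $\mu$ takes its values in $p{\mathbb Z}$, $p>0$. By \cite{Liv}, there is a continuous map $U\Sigma\to\R/p{\mathbb Z}$ whose derivative along the flow is $f$. It induces a homomorphism from $\pi_{1}(U\Sigma)$ to $p{\mathbb Z}$, which takes the value $\mu(\g)$ on the closed orbit of $\g$. The class of the fiber is torsion in homology, so this homomorphism factors through $\G$. Then $\mu(\g^{-1})=-\mu(\g)$, and so $\mu=0$. This again contradicts lemma \ref{zero}.

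Consequently, for any $\e>0$, there are closed orbits $c_{1},\ldots,c_{k}$ whose periods $\mu_{i}$ generate an $\e$-dense subsemigroup of $\R$. Let $O,O'$ be nonempty open subsets of $U\Sigma$. Fix a half orbit from $O$ asymptotic to $c_{1}$, heteroclinic orbits from each $c_{i}$ to $c_{i+1}$, and a half orbit from $c_{k}$ to $O'$. By shadowing, for large integers $n_{i}$, some orbit segment from $O$ to $O'$ follows this chain and turns $n_{i}$ times around $c_{i}$. The integral of $f$ along it is
$$
C+n_{1}\mu_{1}+\cdots+n_{k}\mu_{k}+o(1)\qquad(\min n_{i}\to\infty).
$$
These values are $2\e$-dense in $\R$. So the flow on $U\Sigma\times\R$ is topologically transitive.

Thus $\G gA$ is dense in $\mathcal X$ for some $g$, and the orbit of $g(0)$ is dense in $\mathcal D$. The set of points with this property is an invariant $G_{\delta}$, so it is dense as soon as it is nonempty.\fin

\section{Other dimensions and other groups}

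For a volume preserving affine map $\g$, let $J(\g)$ be the product of the singular values of $L(\g)$ which exceed 1. If $B$ is a ball, then $B\cap\g B$ lies in a box with sides $O(\min(1,s_{i}))$, where the $s_{i}$ are the singular values. So its volume is $O(1/J(\g))$. By the Borel--Cantelli lemma,
\begin{equation}\label{BC}
\sum_{\g\in\G}J(\g)^{-1}<\infty\quad\Longrightarrow\quad\hbox{the action is almost proper.}
\end{equation}

\subsection{End of the proof of theorem \ref{surface}}

The Fuchsian case in dimension 3 was treated in the previous section. With $s_{1}\geq\cdots\geq s_{n}$, we have $J\geq(s_{1}/s_{n})^{1/2}$. R.~Potrie and A.~Sambarino \cite{PS} have shown that, for a Hitchin representation, the exponent of convergence of $\sum(s_{1}/s_{n})^{-s/2}$ is at most $2/(n-1)$, with equality only in the Fuchsian case. So (\ref{BC}) applies if $n\geq4$, or if $n=3$ and the linear part is not Fuchsian.

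For $n=2$, we repeat the construction of \ref{circle} with $S=SL(2,\R)$ and $V^{0}=0$. It gives a continuous family of affine lines, one in each direction. After a half turn, a line comes back with its two sides exchanged. So every point $x$ lies on some $P(c)$. The vector (\ref{relative}) is now bounded. Choose $\g_{t}\in\G$ with $L(\g_{t})^{-1}ca_{t}$ bounded. Then $\g_{t}^{-1}x$ is bounded, and $x$ is recurrent.\fin

\subsection{Proof of theorem \ref{adjoint}}

If $S=SO_{0}(m,1)$, then $\delta\leq m-1=d$, and proposition \ref{critical} applies.

Otherwise $S$ has higher rank, or is the isometry group of a quaternionic hyperbolic space of dimension at least 2 or of the octonionic hyperbolic plane. A lattice in such a group satisfies $H^{1}(\G,{\mathfrak s})=0$ \cite{Weil} \cite{GR} \cite{Mar2}. As our action has no fixed point, $\G$ has infinite covolume.

For the adjoint representation, $J(\g)=e^{2\rho(a(\g))}$, where $a(\g)$ is the Cartan projection and $2\rho$ the sum of the positive roots with multiplicities. For a discrete subgroup of infinite covolume in one of these groups, the series $\sum e^{-2s\rho(a(\g))}$ converges for some $s<1$. This is the gap theorem of K.~Corlette \cite{Cor} in rank one, and of J.-F.~Quint \cite{Qu} in higher rank (see also \cite[Theorem 7.1]{LO}). We conclude by (\ref{BC}).\fin

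\end{document}
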